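\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}
\newcommand{\Z}{\mathbf Z}
\newcommand{\rH}{\mathrm H}
\newcommand{\rd}{\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
\newcommand{\Eb}{\overline E}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\SL}{SL}
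\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title[Finite Gerbes over Global Function Fields]{Finite Gerbes over Global Function Fields\\ with Applications to Rational Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a homogeneous space of a semisimple simply connected group over a global field of characteristic $p>0$, with finite \'etale geometric stabilizer. We prove that the Brauer--Manin obstruction is the only one to the Hasse principle and to weak approximation on $X$, provided that every composition factor of the stabilizer is cyclic or of Lie type in characteristic $p$. The Galois action, the order of the stabilizer and the field of constants are arbitrary.

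The factors of Lie type are treated by a mixing argument on a metaplectic cover. As applications, we solve split embedding problems and Grunwald problems for the same class of groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conjecture of J.-L.\ Colliot-Th\'el\`ene predicts that the Brauer--Manin obstruction controls the Hasse principle and weak approximation on rationally connected varieties. For homogeneous spaces of linear groups over number fields, M.\ Borovoi proved it when the geometric stabilizers are connected \cite{Bor96}. C.\ Demarche and G.\ Lucchini Arteche reduced the general case to homogeneous spaces of $\SL_n$ with finite stabilizers \cite{DLA19}. That case contains the inverse Galois problem and the Grunwald problem, and it is open.

Over number fields, work of J.\ Neukirch \cite{Neu79} and D.\ Harari \cite{Hri07} was followed by the theorem of Y.\ Harpaz and O.\ Wittenberg on supersolvable stabilizers \cite{HW20}. Recently J.\ Demeio settled the case of all solvable stabilizers \cite{Dem26}. Some nonsolvable groups, built from symmetric groups and $A_5$, are treated by E.\ Boughattas and D.\ Neftin \cite{BN24}.

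Over a global field $k$ of characteristic $p>0$, the analogue of Borovoi's theorem is due to Demarche and Harari for reductive groups \cite{DH22}, and to A.\ \DJ onlagi\'c for pseudo-reductive groups and smooth connected stabilizers \cite{Don25}. Less is known for finite stabilizers. The abelian case follows from Poitou--Tate duality. The case of $p$-groups is in \cite{Tan11}, and the theorems of Neukirch and Shafarevich \cite[\S\S 9.5, 9.6]{NSW08} solve particular embedding problems with solvable kernel. We prove the conjecture over $k$ for a class of groups which contains all solvable groups and infinitely many simple ones.

Let us say that a finite group is \emph{of type $\mathrm L(p)$} if each of its composition factors is cyclic or a simple group of Lie type in characteristic $p$. By the latter we mean a nonabelian simple group of the form $\bS^{F_0}/\mathrm{center}$, where $\bS$ is a simple simply connected algebraic group over $\overline{\mathbf F}_p$ and $F_0$ is a Steinberg endomorphism. The twisted groups, including those of Suzuki and Ree, are allowed.

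\begin{mainthm}
Let $X$ be a homogeneous space of a semisimple simply connected group over $k$, whose geometric stabilizer is finite \'etale of type $\mathrm L(p)$. There is a finite subgroup $\mathcal B\subseteq\Br_{\mathrm{nr}}(X)$ of order prime to $p$ such that the closure of $X(k)$ in $\prod_vX(k_v)$ is the set of families orthogonal to $\mathcal B$.
\end{mainthm}

The proof is by descent along a chief series of the stabilizer. At each step one has to choose a fiber which has local points everywhere and no Brauer--Manin obstruction. The difficulty depends on the chief factor $A$:
\begin{itemize}
\item If $A$ is abelian of order prime to $p$, we follow the strategy of \cite{Dem26}. Local points come from an argument which goes back to Scholz, Shafarevich and Neukirch. The obstruction is removed by computing its variation on a grid in terms of R\'edei symbols, an idea related to the work of A.\ Smith \cite{Smi17}. We work with finite groups only, so that no compactification is needed.
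\item If $A$ is of Lie type, we parametrize the fibers by a Lang torsor over a simply connected group $J$. Such torsors are a classical source of Galois covers \cite{Nor94}. Here, however, $J$ may be anisotropic, and the obstruction in the fibers involves the nonzero group $\rH^3(J,\mu_m)$. We interpret the obstruction in Deligne's metaplectic cover of $J(\mathbf A)$ and remove it by a mixing argument. This is the main new step, and it exists only in positive characteristic.
\end{itemize}
Our method does not reach the other finite simple groups. The main results of the paper are:
\begin{itemize}
\item The local-global principle for finite gerbes of type $\mathrm L(p)$ -- Theorem \ref{thmgerbe}
\item The theorem on homogeneous spaces stated above -- Theorem \ref{thmhom}
\item Proper solutions of embedding problems and of Grunwald problems -- Corollaries \ref{corembed} and \ref{corgrunwald}
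\end{itemize}

In \emph{Section 2} we set up the Brauer--Manin pairing for finite gerbes and describe the Brauer groups of all fibers by one finite group. \emph{Section 3} proves descent along abelian quotients of order prime to $p$. \emph{Section 4} proves it along $p$-groups and groups of Lie type. The results are assembled in \emph{Section 5}.

\begin{rem}
We fix some notation. We write $\Gamma=\Gal(k_s/k)$ and $\Gamma_K=\Gal(k_s/K)$, and $\Gamma_v\subseteq\Gamma$ for a decomposition group at $v$. The group of all roots of unity in $k_s$ is $\mu$, written additively in cohomology, and $\wh M=\Hom(M,\mu)$. The prime-to-$p$ part of an integer $j$ is $j'$. Cochains and homomorphisms are continuous.

We freely use class field theory and Poitou--Tate duality \cite{NSW08}. In particular $\mathrm{cd}(\Gamma)=\mathrm{cd}(\Gamma_v)=2$, $\mathrm{cd}_p(\Gamma)\le1$, and $\rH^2(\Gamma,\mu)$ is divisible. We also use the following facts about a semisimple simply connected $k$-group $J$.
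\begin{itemize}
\item The sets $\rH^1(k,J)$ and $\rH^1(k_v,J)$ are trivial (Harder, Bruhat--Tits; see \cite{Har75}).
\item The group $J(k)$ is a lattice in $J(\mathbf A)$ \cite{Har69}.
\item If $J$ splits at $v_0$, then $J(k)J(k_{v_0})$ is dense in $J(\mathbf A)$ \cite{Pra77}. In particular $J$ satisfies weak approximation.
\end{itemize}
\end{rem}

\section{Generalities on Finite Gerbes}

In this section we first recall the Brauer--Manin pairing for embedding problems (cf.\ \cite{PS22}). We then show that the relevant Brauer classes of the fibers of a quotient map come from a fixed finite group. The last subsection explains how to lift local data through a central extension.

\subsection{Sections and the Brauer--Manin Pairing}

\begin{defn}
A \emph{finite gerbe} is an extension of profinite groups $1\to H\to E\to\Gamma\to1$ with $H$ finite. A \emph{section} is a homomorphism $\Gamma\to E$ splitting it, and a \emph{local section} is a homomorphism $s_v:\Gamma_v\to E$ over $\Gamma$. Two local sections are \emph{equivalent} if they are conjugate under $H$.

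A \emph{level} of $E$ is a finite Galois extension $K/k$ together with an isomorphism $E\cong\cE\times_{\Gal(K/k)}\Gamma$, where $\cE$ is an extension of $\Gal(K/k)$ by $H$. Levels exist, and we always enlarge them compatibly. We view local sections as homomorphisms to $\cE$, and call them unramified or tame accordingly. If $v$ splits completely in $K$, a local section is just a homomorphism $\Gamma_v\to H$. A \emph{family} $s=(s_v)$ consists of one local section at each place. It is \emph{adelic} if almost all $s_v$ are unramified.

Put $B(E)=\rH^2(E,\mu)$, and call the classes coming from $\Gamma$ \emph{constant}. For $\beta\in B(E)$, let $\beta(s_v)=\inv_v(s_v^*\beta)$. Let $B_\omega(E)$ be the group of those $\beta$ which, for almost all $v$, vanish on all local sections at $v$. The sum $\langle\beta,s\rangle=\sum_v\beta(s_v)$ is finite if $s$ is adelic or $\beta\in B_\omega(E)$. It vanishes if $\beta$ is constant. We call $s$ \emph{unobstructed} if it is orthogonal to $B_\omega(E)$.
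\end{defn}

A level $K$ is \emph{adapted} to $\beta$ if $\beta$ comes from $\rH^2(\cE,\mu_m)$ for some $m=m'$ such that $\mu_{(m|H|)'}\subseteq K$. Every large level is adapted to $\beta$. Let $\cE_\beta$ be the corresponding extension of $\cE$ by $\mu_m$. For commuting $h_1,h_2\in H$, the commutator of their lifts to $\cE_\beta$ is denoted by $[h_1,h_2]_\beta\in\mu$.

\begin{lem}\label{lemtame}
Let $K$ be adapted to $\beta$ and unramified at $v$. Let $\tau\in\Gamma_v$ generate the tame inertia, and let $\varphi$ be a Frobenius element. If $s_v$ is tame, then $\beta(s_v)=0$ if and only if lifts $\wt\tau,\wt\varphi\in\cE_\beta$ of $s_v(\tau),s_v(\varphi)$ satisfy $\wt\varphi\wt\tau\wt\varphi^{-1}=\wt\tau^{\,q_v}$. Here $q_v$ is the order of the residue field. Moreover:
\begin{enumerate}[(a)]
\item If $v$ splits completely in $K$ and $s_v$ has abelian image, then $\beta(s_v)=0$ if and only if $[s_v(\tau),s_v(\varphi)]_\beta=1$.
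\item We have $\beta(s_v)=0$ if $s_v$ is unramified. The same holds if $v$ splits completely in $K$ and the image of $s_v$ is cyclic or a $p$-group.
\item If $\beta\in B_\omega(E)$, then $[-,-]_\beta$ is trivial.
\end{enumerate}
\end{lem}
\begin{proof}
The class $s_v^*\beta$ vanishes exactly when $s_v$ lifts to $\cE_\beta$. Any lift is tame, and the stated relation, which does not depend on the chosen lifts, is the defining relation of the tame quotient of $\Gamma_v$. In (a) we may discard the $p$-part of the image, and then $q_v\equiv1$ modulo the order of $\wt\tau$. Statement (b) follows. For (c), note that every pair of commuting elements of order prime to $p$ occurs in (a) at every completely split place.
\end{proof}

\begin{lem}\label{lemunram}
Let $K$ be adapted to $\beta\in B_\omega(E)$. Let $L\supseteq k$ be a complete discretely valued field such that $KL/L$ is unramified, and let $s:\Gamma_L\to E$ be a homomorphism over $\Gamma$. Then $s^*\beta\in\Br(L)$ has trivial residue.
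\end{lem}
\begin{proof}
We may assume that $\beta$ is $\ell$-primary. After an extension of $L$ of degree prime to $\ell$, the image of $s$ in $\cE$ is an $\ell$-group. Then $s$ factors through the tame quotient $\wh\Z'(1)\rtimes\Gamma_\kappa$, where $\kappa$ is the residue field. Let $\tau$ generate $\wh\Z'(1)$.

The residue is a character of $\Gamma_\kappa$. It vanishes at $\gamma$ if and only if lifts of $s(\gamma)$ and $s(\tau)$ satisfy $\wt\gamma\wt\tau\wt\gamma^{-1}=\wt\tau^{\,\chi(\gamma)}$, where $\chi$ is the cyclotomic character. By Chebotarev's theorem, the image of $\gamma$ in $\Gal(K/k)$ is the Frobenius at infinitely many places $v$. At each of them $q_v\equiv\chi(\gamma)$ modulo $(m|H|)'$, and the pair $(s(\tau),s(\gamma))$ defines a tame local section. The relation thus follows from Lemma \ref{lemtame}.
\end{proof}

\subsection{The Brauer Groups of the Fibers}\label{ssecfibers}

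Let $N\subseteq H$ be normal in $E$, and put $\Eb=E/N$. For a section $\sigma$ of $\Eb$, the preimage $E_\sigma\subseteq E$ of $\sigma(\Gamma)$ is a gerbe with kernel $N$.

\begin{defn}
We say that \emph{descent holds} for $(E,N)$ if the following is true. For every unobstructed family $s$ of $E$ and every finite set of places $S$, there are a section $\sigma$ of $\Eb$ and an unobstructed family of $E_\sigma$ which is equivalent in $E$ to $s_v$ at all $v\in S$.
\end{defn}

Put $m=(|N|^2)'$ and fix a level $K_0\supseteq\mu_{(m|N|)'}$. Let $\cQ=\cE/N$. We call $\sigma$ \emph{proper} if $\Gamma\to\cQ$ is surjective. Consider the finite group
$$R=\rH^2\big(C^\bullet(\cE,\mu_m)/C^\bullet(\cQ,\mu_m)\big).$$
It plays the role of the horizontal Brauer group of \cite{Dem26}. Represent each $\rho\in R$ by a $2$-cochain $b_\rho$ on $\cE$ whose coboundary is a cocycle $c_\rho$ on $\cQ$.

Since $\rH^3(\Gamma,\mu)=0$, we can write $\sigma^*c_\rho=\rd a$. Then $b_\rho-a$ defines a class $\beta_{\rho,\sigma}\in B(E_\sigma)$, unique up to a constant. For an adelic family $s$ lifting $\sigma$, put
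\begin{equation}\label{eqob}
\ob_\rho(\sigma,s)=\langle\beta_{\rho,\sigma},s\rangle=\sum\nolimits_v\inv_v(s_v^*b_\rho-a).
\end{equation}
This is additive in $\rho$. If $c_\rho=\rd e$ on $\Eb$, then $\ob_\rho(\sigma,s)=\langle\beta_\rho,s\rangle$ for the class $\beta_\rho=b_\rho-e\in B(E)$, which does not depend on $\sigma$.

\begin{lem}\label{lemuniform}
If $\sigma$ is proper, every class in $B_\omega(E_\sigma)$ equals some $\beta_{\rho,\sigma}$ up to a constant. In particular, $B_\omega(E)$ is finite modulo constants for every finite gerbe $E$.
\end{lem}
\begin{proof}
Let $\beta\in B_\omega(E_\sigma)$. By the Hochschild--Serre spectral sequence, $m\beta$ is constant. The constants are divisible, so we may assume that $\beta$ comes from $\rH^2(E_\sigma,\mu_m)$. Let $\Delta=\ker(\Gamma\to\cQ)$. The restriction of $\beta$ to $N\times\Delta\subseteq E_\sigma$ has three K\"unneth components:
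$$\beta_N\in\rH^2(N,\mu_m),\qquad\psi\in\Hom(\Delta,\Hom(N,\mu_m)),\qquad\beta_\Delta\in\rH^2(\Delta,\mu_m).$$

We claim that $\psi=0$. Take $\delta\in\Delta$ and $h\in N$ of order prime to $p$. There are infinitely many $v$ with $\Gamma_v\subseteq\Delta$ at which $\beta_\Delta$ is trivial, $\psi$ is unramified and $\psi(\varphi)=\psi(\delta)$. A totally ramified character $\kappa:\Gamma_v\twoheadrightarrow\langle h\rangle$ defines a local section. On it $\beta_N$ vanishes by Lemma \ref{lemtame}(b), so $\beta$ takes the value $\pm\inv_v(\kappa\cup\psi)$. This is zero only if $\psi(\delta)(h)=0$, which proves the claim.

Now consider the complex of $\cQ$-modules $D=\tau_{\ge1}\mathrm R\Gamma(N,\mu_m)$. We have
$$R=\rH^2(\cQ,D),\qquad\rH^2(E_\sigma,\mu_m)/\rH^2(\Gamma,\mu_m)=\rH^2(\Gamma,D).$$
The cone of $D\to\mathrm R\Gamma(\Delta,D)$ has no cohomology in degrees $\le1$, and has cohomology $\Hom(\Delta,\Hom(N,\mu_m))$ in degree $2$. Hence the sequence
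$$R\longrightarrow\rH^2(\Gamma,D)\longrightarrow\Hom(\Delta,\Hom(N,\mu_m))$$
is exact, and $\beta$ comes from $R$. For the last statement, take $N=H$.
\end{proof}

To prove descent, it therefore suffices to find a proper $\sigma$ and an adelic lift $s$, with the prescribed behavior on $S$, such that all $\ob_\rho(\sigma,s)$ vanish. The next statement is a form of Harari's formal lemma \cite{Hri94}.

\begin{lem}\label{lemformal}
Let $s$ be unobstructed, $S$ a finite set of places and $B\subseteq B(E)$ a finite subgroup. There is an unobstructed adelic family which agrees with $s$ on $S$ and is orthogonal to $B$.
\end{lem}
\begin{proof}
Enlarge $B$ so that it generates $B_\omega(E)$ modulo constants, and put $B_0=B\cap B_\omega(E)$. Each local section defines a character of $B$. The characters which occur at infinitely many places generate the annihilator of $B_0$.

Enlarge $S$ so that, outside $S$, all local sections kill $B_0$ and unramified sections exist and kill $B$. The sum of the characters of the $s_v$ for $v\in S$ then kills $B_0$. Its negative is therefore a sum of characters which occur infinitely often. Realize these at distinct places outside $S$, and take unramified sections elsewhere.
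\end{proof}

\subsection{Central Extensions}

Let $E'\to E$ be a surjection of finite gerbes whose kernel $M$ has order prime to $p$ and is central in the kernel $H'$ of $E'$. For $\alpha\in\rH^2(\Gamma,M)$, let $M_\alpha$ be the corresponding extension of $\Gamma$ by $M$. The \emph{twist} $E'_\alpha$ is the quotient of $E'\times_\Gamma M_\alpha$ by the antidiagonal copy of $M$. It again maps onto $E$ with kernel $M$. Let $q$ denote the quotient map.

\begin{lem}\label{lemcentral}
Let $s$ be an unobstructed family of $E$ and $S$ a finite set of places. Then some twist $E'_\alpha$ has an unobstructed family which lifts $s_v$ for all $v\in S$.
\end{lem}
\begin{proof}
Let $\beta\in B_\omega(E')$. By Lemma \ref{lemtame}(c), its commutator pairing vanishes on $M\times H'$. So $\beta$ vanishes in $\rH^2(M,\mu)=\Hom(\Lambda^2M,\mu)$, and its Hochschild--Serre component in $\rH^1(E,\wh M)$ is trivial on $H$. This component is thus a class $\lambda(\beta)\in\rH^1(\Gamma,\wh M)$, which vanishes exactly when $\beta$ comes from $B(E)$. Since $\rH^3(\Gamma,\mu)=0$, every $\eta\in\rH^1(\Gamma,\wh M)$ is the component of a class $\beta_\eta\in B(M_\alpha)$ which vanishes on $M$.

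Let $\beta''\in B_\omega(E'_\alpha)$ and $\eta=\lambda(\beta'')$. The class $q^*\beta''-\beta_\eta$ has trivial components with respect to the second copy of $M$. Hence
\begin{equation}\label{eqtwist}
q^*\beta''=\beta+\beta_\eta\qquad\text{for some }\beta\in B(E').
\end{equation}
Evaluate this on pairs consisting of a local section of $E'$ and an unramified section of $M_\alpha$. We find that $\beta\in B_\omega(E')$. Comparing the components for the first copy of $M$ gives $\lambda(\beta)=\eta$.

Let $B_1\subseteq B(E)$ be the preimage of $B_\omega(E')$. It is finite modulo constants, because the kernel of $B(E)\to B(E')$ is the image of $\wh M^\Gamma$. By the previous paragraph, $B_1$ contains the preimage of $B_\omega(E'_\alpha)$ for every $\alpha$. By Lemma \ref{lemformal}, we may assume that $s$ is adelic and orthogonal to $B_1$.

The obstructions $o_v\in\rH^2(\Gamma_v,M)$ to lifting the $s_v$ are then almost all zero, and together they are orthogonal to $\wh M^\Gamma$. By the Poitou--Tate sequence they come from a global class. After twisting $E'$, the family $s$ therefore lifts to a family $s'$. The character $\langle-,s'\rangle$ of $B_\omega(E')$ kills $\ker\lambda$. So it has the form $\theta\circ\lambda$, for a character $\theta$ of the finite group $D=\lambda(B_\omega(E'))$.

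Let $\alpha\in\Sh^2(M)$ and let $u$ be an adelic family of $M_\alpha$. For $\eta\in\Sh^1(\wh M)$, the number $\langle\beta_\eta,u\rangle$ is, up to sign, the Poitou--Tate pairing of $\alpha$ and $\eta$. This is the definition of that pairing by cochains \cite[I, \S4]{Mil06}. The pairing is perfect. By local duality, changing finitely many $u_v$ adds to $\eta\mapsto\langle\beta_\eta,u\rangle$ an arbitrary character of $D/(D\cap\Sh^1(\wh M))$. We may thus choose $\alpha$ and $u$ with $\langle\beta_\eta,u\rangle=-\theta(\eta)$ for all $\eta\in D$. By \eqref{eqtwist}, the family $q(s',u)$ is unobstructed.
\end{proof}

\section{Tame Descent}\label{sectame}

In this section we prove the following statement. The first subsection replaces the quotient $A$ by an induced module and studies its cohomology. The second constructs sections whose ramification outside a given set is harmless, and the third varies them so as to remove the obstruction.

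\subsection{Reduction to an Induced Module}

\begin{prop}\label{proptame}
If $A=H/N$ is a simple $\mathbf F_\ell[\Gamma]$-module with $\ell\ne p$, then descent holds for $(E,N)$.
\end{prop}

Keep the notation of Subsection \ref{ssecfibers} and put $n=\ell^3$. Let $\mathbf F_q$ be the field of constants of $k$. Choose a finite Galois extension $K/k$, with group $G$, which contains $K_0$ and the quadratic extension of $\mathbf F_q(\mu_n)$. Then \emph{every involution in $G$ acts trivially on $\mu_n$}, because $G$ acts on the constants through a cyclic group.

The module $P=\mu_n\otimes\Z[G]$ surjects onto $A$. Since $\mathrm{cd}(\Gamma)=2$, the gerbe $\Eb$ is a quotient of a gerbe $\wt E$ with kernel $P$. Put $E'=E\times_{\Eb}\wt E$, with kernel $H'$. By Lemma \ref{lemcentral} we may twist $\wt E$ so that the given family lifts on $S$ to an unobstructed family of $E'$. Now $\rH^2(\Gamma,P)=\Br(K)[n]$ satisfies the Hasse principle, so $\wt E\cong P\rtimes\Gamma$.

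It suffices to treat $E'\to\wt E$, which has the same fibers as $E\to\Eb$. We pull $b_\rho$ and $c_\rho$ back to $E'$ and $\wt E$. Let $R_0\subseteq R$ consist of those $\rho$ for which $c_\rho$ is trivial in $\rH^3(\wt E,\mu)$. For these we have classes $\beta_\rho\in B(E')$ as in Subsection \ref{ssecfibers}.

Fix a splitting $\wt E=P\rtimes\Gamma$, and let $X:\wt E\to P$ be the tautological cocycle. On $P^r\rtimes\Gamma$ there are $r$ such cocycles $X_1,\dots,X_r$. For $I\subseteq\{1,\dots,r\}$, let $m_I:P^r\rtimes\Gamma\to P\rtimes\Gamma$ add the coordinates in $I$. Put $\partial^rc=\sum_I(-1)^{r-|I|}m_I^*c$.

Call a cochain on $P^r\rtimes\Gamma$ \emph{reduced} if it vanishes on each of the $r$ subgroups on which one coordinate is zero. For example, $\partial^rc$ is reduced. The reduced cochains form a direct summand of the cochain complex, cut out by commuting idempotents. The reduced part of $\rH^j(P^r,\mu)$ vanishes for $j<r$ and equals $\Hom(P^{\otimes r},\mu)$ for $j=r$.

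\begin{lem}\label{lemtrich}
Let $c$ be a $3$-cocycle on $\wt E$, with values in $\mu$, pulled back from $\Eb$. Then
$$\partial^3c=\tau(X_1\cup X_2\cup X_3)+\rd e$$
with $\tau\in\Hom(P^{\otimes3},\mu)^\Gamma$ and $e$ reduced. One of the following holds:
\begin{enumerate}[(a)]
\item $\tau\ne0$.
\item $\tau=0$ and $\partial^2c=\chi\cup X_1\cup X_2+\rd e'$, where $e'$ is reduced and $\chi$ is a cocycle with nonzero class in $\rH^1(\Gamma,\Hom(P^{\otimes2},\mu))$.
\item $c$ is cohomologous to $\gamma\cup X$ for some $\gamma\in\rH^2(\Gamma,\wh P)$.
\end{enumerate}
\end{lem}
\begin{proof}
The first statement follows from the reduced part of the Hochschild--Serre spectral sequence.

The group $\rH^3(A,\mu)$ is killed by $\ell$, so $c|_A$ comes from $\rH^3(A,\mathbf F_\ell)$. Let $(x_i)$ be a basis of $\rH^1(A,\mathbf F_\ell)$. Then $c|_A$ is a combination of the classes $x_ix_jx_h$, for $i<j<h$, and of multiples of Bocksteins. The Bocksteins vanish on $P_2=P/\ell^2P$. If some $x_ix_jx_h$ occurs, then $\tau\ne0$, since $\tau$ is the corresponding combination of determinants.

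Otherwise $\tau=0$ and $c|_{P_2}$ is trivial. Then $c$ has a component $\theta\in\rH^1(\Gamma,\Hom(\Lambda^2P,\mu))$, which comes from $\Hom(\Lambda^2P_2,\mu)$. The formula in (b) holds with $\pm\chi$ the image of $\theta$.

Suppose that the class of $\chi$ is zero. Then $\theta$ vanishes on $\Gamma_K$, so it is inflated from a cocycle of $G$ with values in the $\ell^2$-torsion of $\Hom(\Lambda^2P,\mu)$. This $G$-module is a sum of free $(\Z/n)[G]$-modules and of modules induced from subgroups of order $2$ acting on $\Z/n$ by $-1$. Here we use the condition on involutions. The first cohomology group of a summand of the second kind is $(\Z/n)/2$, and the $\ell^2$-torsion maps to zero in it because $n=\ell^3$. Hence $\theta=0$. As $\rH^3(\Gamma,\mu)=0$, we are in case (c).
\end{proof}

\begin{lem}\label{lemlinear}
\begin{enumerate}[(a)]
\item Let $c_\rho$ be cohomologous to $\gamma\cup X$, and let $h\in H'$ lift an element $t\in P^{\Gamma_v}$. Replacing $s_v$ by $hs_vh^{-1}$ changes $\ob_\rho$ by $\pm\inv_v\gamma(t)$. If $\gamma\ne0$, this is nonzero for some $v$ and $t$.
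\item Every $\Gamma$-invariant alternating form $\omega$ on $P$, with values in $\mu$, is the commutator pairing of a class $\beta_\omega\in B(\wt E)$.
\end{enumerate}
\end{lem}
\begin{proof}
The element $t$ centralizes every local section $\sigma_v$ of $\wt E$, so we get a homomorphism $\wh\Z\times\Gamma_v\to\wt E$. The component of the pullback of $\gamma\cup X$ in $\rH^1(\wh\Z,\rH^2(\Gamma_v,\mu))$ is $\pm\gamma(t)$.

Let $\iota_h$ be the standard homotopy with $\mathrm{int}(h)^*-1=\rd\iota_h+\iota_h\rd$. Up to a coboundary,
$$(hs_vh^{-1})^*b_\rho-s_v^*b_\rho=\sigma_v^*\iota_tc_\rho,$$
and the right side represents that component up to sign. The module $\wh P$ is induced from $\Z/n\cong\mu_n$ over $K$, so a nonzero $\gamma$ is nonzero at some $v$. Local duality now gives (a).

The same computation shows that $\gamma\mapsto\gamma\cup X$ is injective. Hence the differential $\rH^2(P,\mu)^\Gamma\to\rH^2(\Gamma,\wh P)$ vanishes. Together with $\rH^3(\Gamma,\mu)=0$, this gives (b).
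\end{proof}

We normalize each $\beta_\omega$ to vanish on the zero section of $P\rtimes\Gamma$.

\subsection{Sections with Cyclic Decomposition Groups}

We identify $\rH^1(\Gamma,P)$ with $K^\times/K^{\times n}$ and $\rH^1(\Gamma_v,P)$ with $(K\otimes k_v)^\times/n$. On $\Gamma_K$, the class of $x$ is the homomorphism $\sum_g\kappa_{gx}\otimes g$, where $\kappa$ denotes the Kummer character.

Let $K'\supseteq K$ be a level adapted to all $\beta_\omega$. Let $S_1$ be a nonempty finite set of places containing those ramified in $K'$. Let $K_1$ be the maximal abelian extension of $K$ of exponent dividing $n$ which is unramified outside $S_1$. Finally, let $\Omega\supseteq K'K_1$ be finite Galois over $k$ and unramified outside $S_1$.

\begin{lem}\label{lemcluster}
Let $\xi=(\xi_v)\in\prod_{v\in S_1}\rH^1(\Gamma_v,P)$ satisfy $\sum_{v\in S_1}\beta_\omega(\xi_v)=0$ for all $\omega$. Let $w\in\Gal(\Omega/K')$ restrict on $K_1$ to the inverse of the Artin symbol of $\xi$. Then there are $x\in K^\times/K^{\times n}$ and primes $\mathfrak P_1,\dots,\mathfrak P_{n+1}$ of $K$ with the following properties.
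\begin{enumerate}[(1)]
\item The $\mathfrak P_i$ lie over distinct places outside $S_1$ and outside any prescribed finite set. Each is the restriction of a prime of $\Omega$ whose Frobenius over $k$ is $w$.
\item The class $x$ localizes to $\xi$, and its divisor outside $S_1$ is $\sum\mathfrak P_i$ modulo $n$.
\item The class $x$ is an $n$-th power at $g\mathfrak P_i$ for all $i$ and all $g\ne1$.
\end{enumerate}
\end{lem}
\begin{proof}
Call $\pi\in K^\times/K^{\times n}$ \emph{prime} if it localizes to $\xi$ and its divisor outside $S_1$ is a single $\mathfrak P$ as in (1).

Prime elements exist, with arbitrary prescribed unit classes above any finite set $T$ disjoint from $S_1$. To see this, define $K_2$ like $K_1$, but for $S_1\cup T$. Then $K_2\cap\Omega=K_1$. So infinitely many $\mathfrak P$ as in (1) have as their Frobenius in $K_2$ the inverse of the Artin symbol of the prescribed local data. Class field theory then gives $\pi$.

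For prime elements $\pi,\pi'$ which are equal or lie over distinct places, define a function on $G\setminus\{1\}$ by the power residue symbols:
$$\lambda(\pi,\pi')(g)=\Big(\frac{g\pi}{\mathfrak P'}\Big)\in\mu_n.$$
We write these functions additively and put $f^*(g)=g\,f(g^{-1})$. Hilbert reciprocity gives $\lambda(\pi,\pi')=\lambda(\pi',\pi)^*+\varepsilon$, where $\varepsilon$ depends only on $\xi$.

We claim that $f=\lambda(\pi,\pi)$ has the form $b+b^*$. By reciprocity, $\beta_\omega(\pi)$ vanishes at the place below $\mathfrak P$. By Lemma \ref{lemtame}(a), this means that
$$\sum\nolimits_{g\ne1}\omega(\zeta\otimes1,f(g)\otimes g)=0$$
for a generator $\zeta$ of $\mu_n$. An invariant $\omega$ is given by $\omega(\zeta\otimes1,z\otimes g)=a(g)z$ with $a(g)\in\Z/n$. The only condition is $a(g^{-1})=-u_ga(g)$, where $g$ acts on $\mu_n$ by $u_g$. It follows that $f(g)=gf(g^{-1})$ if $g^2\ne1$. It also follows that $f(g)\in2\mu_n$ if $g^2=1$, since then $u_g=1$. This proves the claim. In particular $f=f^*$, so $\varepsilon=0$.

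For each possible $f$, fix $b_f$ with $f=b_f+b_f^*$. We look for prime elements $\pi_i$, indexed by $i\in\Z/(n+1)$, such that
$$\lambda(\pi_i,\pi_i)=f,\qquad\lambda(\pi_{i+1},\pi_i)=-b_f,\qquad\lambda(\pi_i,\pi_{i+1})=-b_f^*,$$
and such that all other $\lambda(\pi_i,\pi_j)$ vanish. Keep one list for each $f$, initially empty. At each step choose a prime element whose symbols with the members of every list are those required of the next member of that list. Append it to the list given by its own value of $f$. Eventually some list has $n+1$ members.

Let $x$ be their product. It localizes to $(n+1)\xi=\xi$, and $\sum_i\lambda(\pi_i,\pi_j)=f-b_f-b_f^*=0$ for each $j$. This is (3).
\end{proof}

Suppose that $K'$ is also a level of $E'$, adapted to the $\beta_\rho$ for $\rho\in R_0$. At the place $v$ below $\mathfrak P_i$, the section defined by $x$ is a Kummer character with cyclic image in $P$. Lift a generator of this image to an element $h\in H'$ of $\ell$-power order. Since $k_v$ contains the roots of unity of order $\mathrm{ord}(h)$, the section lifts to a local section of $E'$ with image $\langle h\rangle$. We call this a \emph{cyclic lift}. All $\beta_\rho$ vanish on it, by Lemma \ref{lemtame}(b).

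\subsection{Variation of the Obstruction}

\begin{proof}[Proof of Proposition \ref{proptame}]
\emph{Step 1: The classes in $R_0$.} Choose $K'$ as above. Apply Lemma \ref{lemformal} on $E'$ to the classes $\beta_\rho$ for $\rho\in R_0$, to the $\beta_\omega$, and to the classes $\eta\cup X$ for
$$\eta\in\Hom(\Gal(K'/K),\Z/n)\subseteq\rH^1(\Gamma,\wh P).$$
Enlarge $S$ so that $K'$ and the resulting family $s$ are unramified outside $S$. Let $\xi_v\in\rH^1(\Gamma_v,P)$ be the image of $s_v$.

We apply Lemma \ref{lemcluster} with $S_1=S$. Orthogonality to the $\eta\cup X$ says that the Artin symbol of $(\xi_v)_{v\in S}$ is trivial on $K'\cap K_1$, so a suitable $w$ exists. We get a section $\sigma_0$ of $\wt E$. Lift it by conjugates of the $s_v$ on $S$, by cyclic lifts at the new ramified places, and by unramified sections elsewhere. This adelic family, which we again call $s$, is orthogonal to all $\beta_\rho$ with $\rho\in R_0$.

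From now on we split $\wt E=P\rtimes\Gamma$ by $\sigma_0$, and we renormalize the $\beta_\omega$. Apply Lemma \ref{lemtrich} to each $c_\rho$ with this splitting. Enlarge $K'$ so that all the resulting $e,e',\chi,\gamma$ are inflated from level $K'$, and so that $K'$ is adapted to the $\beta_\omega$. Enlarge $S$ so that $K'$ and $s$ are unramified outside $S$ and $\mathrm{Pic}(\cO_{K,S})=0$. Then
\begin{equation}\label{eqRzero}
\sum\nolimits_{v\in S}\beta_\rho(s_v)=0\qquad\text{for }\rho\in R_0.
\end{equation}

\emph{Step 2: The grid.} Fix an integer $L$ with $(2/L)^{1/8}<1/|R|$. Apply Lemma \ref{lemcluster} $2L$ times with $\xi=0$, each time letting $S_1$ consist of $S$ and all the places used before. We get two sets $Y_1,Y_2\subseteq Z^1(\Gamma,P)$ of $L$ cocycles each.

Each of these cocycles is locally trivial on $S$ and at the ramified places of the others. For earlier places this is the condition $\xi=0$. For later places it holds because they split completely in the corresponding field $K_1$.

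Now let $S_1$ consist of $S$ and all these places. Let $\Gamma_1$ be the Galois group of the maximal extension of $k$ unramified outside $S_1$. Consider the following finitely many cocycles $z\in Z^2(\Gamma_1,\wh P)$, where $y_i\in Y_i$:
$$z=\tau(y_1\cup y_2)\ \text{ for $\rho$ in case (a)},\qquad z=\chi\cup y_2\ \text{ for $\rho$ in case (b)}.$$
Each is trivial at all $v\in S_1$, since one of its two factors is. As $\mathrm{Pic}(\cO_{K,S_1})=0$, we can write $z=\rd u_z$ with $u_z\in C^1(\Gamma_1,\wh P)$.

Choose $\Omega$ so that all $u_z$ factor through it, and put $W=\Gal(\Omega/K'K_1)$. On $W$ the cochain $u_z$ is a homomorphism. Restricting its values to $\mu_n\otimes1\subseteq P$ gives a character
$$\phi_z:W\longrightarrow\Hom(\mu_n,\mu_n)=\Z/n.$$
For each $w\in W$, Lemma \ref{lemcluster} with $\xi=0$ gives a cocycle $y_w$. We choose these with disjoint ramification and let $Y_3=\{y_w\}_{w\in W}$. At their ramified places we take the decomposition groups given by condition (1) of that lemma.

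The inertia groups at the new places, with their conjugates, show that
\begin{equation}\label{eqsurj}
(y)_y:\Gamma_{K'}\longrightarrow P^{Y_1\sqcup Y_2\sqcup Y_3}\quad\text{is surjective}.
\end{equation}
In particular, every sum $y_1+y_2+y_3$ is a proper section.

We may also assume that all $y$ vanish identically on $\Gamma_v$ for $v\in S$. Indeed, write $y|_{\Gamma_v}=\rd t_y$. By \eqref{eqsurj} there is $\delta\in\Gamma_{K'}$ with $y(\delta)=t_y$ for all $y$. It suffices to conjugate $\Gamma_v$ and $s_v$ by $\delta$.

For $y_i\in Y_i$ and $I\subseteq\{1,2,3\}$, lift the section $\sigma_I=\sum_{i\in I}y_i$ as follows. Take $s_v$ for $v\in S$, a cyclic lift where $\sigma_I$ is ramified outside $S$, and an unramified lift elsewhere. Make each choice depend only on $\sigma_I|_{\Gamma_v}$. Call the resulting value of \eqref{eqob} $f_\rho((y_i)_{i\in I})$.

\emph{Step 3: The variation.} We claim that the alternating sums of these values are
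\begin{equation}\label{eqvar}
\partial^3f_\rho(y_1,y_2,y_w)=\pm\tfrac1n\phi_{\tau(y_1\cup y_2)}(w),\qquad
\partial^2f_\rho(y_2,y_w)=\pm\tfrac1n\phi_{\chi\cup y_2}(w)
\end{equation}
in cases (a) and (b) respectively, and that $\partial^3f_\rho=0$ in case (b).

Consider the first formula, and write $y=(y_1,y_2,y_w)$. The alternating sum of the global cochains $a$ in \eqref{eqob} has coboundary $y^*\partial^3c_\rho=z\cup y_w+\rd(y^*e)$. By reciprocity we may replace it by $u_z\cup y_w+y^*e$. We now compute the local terms.
\begin{itemize}
\item If $v\in S_1$, then $y_w$ vanishes on $\Gamma_v$. The terms $s_v^*b_\rho$ cancel in pairs, and $y^*e$ and $u_z\cup y_w$ vanish on $\Gamma_v$.
\item If $y_w$ is ramified at $v$, then $y_2$ vanishes on $\Gamma_v$. Only $u_z\cup y_w$ remains, and its invariant is $\pm\phi_z(w)/n$, with a fixed sign. There are $n+1$ such places.
\item At all other places every cochain is unramified, so the local term is zero.
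\end{itemize}
This proves the first formula. The other two statements are proved in the same way, the last one with $u_z=0$.

Next we show that these characters are sufficiently distinct. Let $y_i\ne y_i'$ in $Y_i$, and let $z$ be either $\tau((y_1-y_1')\cup(y_2-y_2'))$ or $\chi\cup(y_2-y_2')$. Let $u$ and $\phi$ be the corresponding alternating sums of the chosen cochains and characters. We claim that $\phi\ne0$.

On $\Gamma_K$ the cocycle $z$ is bimultiplicative. Therefore, for $\alpha\in\Gamma_K$ and $\beta\in\Gamma_{K'}$,
$$u([\alpha,\beta])=z(\beta,\alpha)-z(\alpha,\beta),$$
and $[\alpha,\beta]$ fixes $K'K_1$. In case (a), the nonzero invariant form $\tau$ is nonzero on $P\otimes P\otimes(\mu_n\otimes1)$. By \eqref{eqsurj} we can choose $\alpha,\beta$ with $z(\beta,\alpha)=0$ and $z(\alpha,\beta)$ nonzero on $\mu_n\otimes1$.

In case (b), the module $\Hom(P^{\otimes2},\mu)$ is induced, so $\chi|_{\Gamma_K}\ne0$. The image of this homomorphism is $G$-stable, so some $\chi(\alpha)$ is nonzero on $P\otimes(\mu_n\otimes1)$. We have $z(\beta,\alpha)=0$ because $\chi$ vanishes on $\Gamma_{K'}$, and \eqref{eqsurj} again gives a suitable $\beta$. This proves the claim.

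\emph{Step 4: Averaging.} For $t\in\prod_{v\in S}P^{\Gamma_v}$, conjugate the $s_v$ as in Lemma \ref{lemlinear}(a). Denote the resulting obstruction of $y_1+y_2+y_3$ by $f_\rho(y,t)$. Step 3 applies for each fixed $t$. Let $\mathcal A_\rho$ be the average of $\exp(2\pi if_\rho(y,t))$ over all $y\in Y_1\times Y_2\times Y_3$ and all $t$.

If $\rho\in R_0$, then $f_\rho=0$ by \eqref{eqRzero}, so $\mathcal A_\rho=1$. If $\rho\notin R_0$ is in case (c), then $\gamma$ is nonzero at some place of $S$, as it is unramified elsewhere. So $\mathcal A_\rho=0$ by Lemma \ref{lemlinear}(a).

In case (a), $f_\rho$ differs from $\partial^3f_\rho$ by a sum of functions which each omit one of $y_1,y_2,y_3$. Three applications of the Cauchy--Schwarz inequality remove these functions. They bound $|\mathcal A_\rho|^8$ by the average over $y_1,y_1',y_2,y_2'$ of
$$\Big|\frac1{|W|}\sum\nolimits_{w\in W}\exp\big(2\pi i\,\phi(w)/n\big)\Big|^2,$$
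where $\phi$ is the alternating sum from Step 3. This term vanishes unless $y_1=y_1'$ or $y_2=y_2'$. Hence $|\mathcal A_\rho|^8\le2/L$.

In case (b), fix $y_1$. Since $\partial^3f_\rho=0$, the function $f_\rho$ differs from $\partial^2f_\rho(y_2,y_3)$ by a function of $y_2$ plus a function of $y_3$. The same argument gives $|\mathcal A_\rho|^4\le1/L$.

The proportion of pairs $(y,t)$ at which all $f_\rho$ vanish is $|R|^{-1}\sum_\rho\mathcal A_\rho$. It is positive by the choice of $L$. We conclude by Lemma \ref{lemuniform}.
\end{proof}

\section{Wild Descent}

In this section we treat the remaining chief factors. The first subsection settles the easy case of $p$-groups and parametrizes the sections by a Lang torsor in the case of Lie type. The second expresses the obstruction in a metaplectic cover. The third contains the mixing argument.

\subsection{Lang Torsors}\label{sseclang}

We will use the following way of forcing properness. Add to $S$ finitely many places which split completely in a given level, and prescribe there unramified sections whose Frobenius elements run through $H$. This does not affect any Brauer class to which the level is adapted. A section of $E/N$ with these localizations is proper, because no proper subgroup of the finite group $H/N$ meets every conjugacy class.

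\begin{prop}\label{propp}
If $A=H/N$ is an elementary abelian $p$-group, then descent holds for $(E,N)$.
\end{prop}
\begin{proof}
Here $\Eb=A\rtimes\Gamma$ and $\rH^3(\Eb,\mu)=0$, so $\beta_\rho\in B(E)$ is defined for all $\rho\in R$. Choose a level $K'$ adapted to these classes. By Lemma \ref{lemformal} we may assume that $K'$ is unramified outside $S$ and that $\sum_{v\in S}\beta_\rho(s_v)=0$ for all $\rho$. Add places forcing properness, and choose $v_0\notin S$ completely split in $K'$.

Over $\cO_S$ there is a twisted Artin--Schreier sequence $0\to A\to V\to V\to0$, with $V$ a vector group. Strong approximation for $V$ gives a section $\sigma$ with the prescribed classes on $S$ which is unramified outside $S\cup\{v_0\}$. At $v_0$ it lifts to a Sylow $p$-subgroup of $H$, because the maximal pro-$p$ quotient of $\Gamma_{v_0}$ is free. Take unramified lifts at the remaining places. By Lemma \ref{lemtame}(b), all $\ob_\rho$ vanish.
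\end{proof}

\begin{prop}\label{proplie}
If $A=H/N$ is a power of a simple group of Lie type in characteristic $p$, then descent holds for $(E,N)$.
\end{prop}

The proof occupies the rest of the section. We first make all automorphisms of $A$ algebraic.

\begin{lem}\label{lemmodel}
There is a split semisimple simply connected $\mathbf F_p$-group $\bL$, with a Steinberg endomorphism $F$ preserving a split maximal torus $T$ and opposite Borel subgroups $TU^\pm$, such that $A$ is the quotient of $\wt A=\bL^F$ by its center. Moreover, $\Aut(A)\times\Gamma$ acts on $\bL_{k_s}$ by semi-automorphisms which commute with $F$. This action induces the tautological action of the first factor on $A$, and $A$ acts by the inner automorphisms coming from $\wt A$.
\end{lem}
\begin{proof}
Taking products, we may assume that $A=\bS^{F_0}/\mathrm{center}$ is simple. Let $\psi$ be the Frobenius of the split group $\bS$ over $\mathbf F_p$. For $B_2$ and $F_4$ with $p=2$, and for $G_2$ with $p=3$, let $\psi$ be instead its square root, the special isogeny. We may write $F_0=\theta\psi^d$, with $\theta$ in the group $\Theta$ of pinned automorphisms. By Steinberg's theorem \cite[\S2.5]{GLS98},
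$$\Aut(A)=\big(\bS_{\mathrm{ad}}^{F_0}\rtimes(C_\Theta(\theta)\times\langle\psi\rangle)\big)/\langle\theta\psi^d\rangle.$$

Put $\bL=\{(g_i)\in\bS^\Z:\theta g_{i+d}=g_i\}\cong\bS^d$ and $F(g)_i=\psi(g_{i-1})$. Then $\bL^F=\bS^{F_0}$. Let $\bS_{\mathrm{ad}}^{F_0}=\bL_{\mathrm{ad}}^F$ act by conjugation, let $C_\Theta(\theta)$ act coordinatewise, and let $\psi$ act by the shift $(g_i)\mapsto(g_{i+1})$. This defines an algebraic action of $\Aut(A)$ which commutes with $F$.

It is normalized by the action of $\Gamma$ coming from the $\mathbf F_p$-structure. The resulting semidirect product is isomorphic to $\Aut(A)\times\Gamma$ through its action on $A$.
\end{proof}

The center $M$ of $\wt A$ has order prime to $p$. The outer action $\Gamma\to\Out(A)\to\Out(\wt A)$ is realized by a gerbe $\wt E$ with kernel $\wt A$, because the Eilenberg--MacLane obstruction lies in $\rH^3(\Gamma,M)=0$. Since $A$ has trivial center, $\wt E/M\cong\Eb$.

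By Lemma \ref{lemcentral}, after twisting $\wt E$ we may replace $E$ by $E\times_{\Eb}\wt E$. So from now on $E/N=\wt E$. This group acts on $\bL_{k_s}$ through $\Aut(A)\times\Gamma$. Let $\mathscr L(g)=g^{-1}F(g)$ be the Lang map, which is a finite \'etale torsor under $\wt A$.

\begin{lem}\label{lemsection}
The gerbe $\wt E$ has a section.
\end{lem}
\begin{proof}
Consider the extension $\mathbf E=(\bL(k_s)\rtimes\wt E)/\wt A$ of $\Gamma$ by $\bL(k_s)$. It defines a class in the nonabelian $\rH^2$ set of an \'etale band represented by $\bL$. Over a global function field, every such class with $\bL$ semisimple is neutral. This is Douai's theorem \cite{Dou76}; for the \'etale form used here, see \cite[Thm.\ B.3.6 and Cor.\ 4.1.2]{Don25}. So $\mathbf E$ has a section $\xi$, which defines a $k$-form $\bL_\xi$.

Extend $F$ to $\mathbf E$ by the identity on $\wt E$. Its group of fixed points is $\wt E$. The sections $\xi$ and $F\xi$ differ by a cocycle of $\bL_\xi$. As $\rH^1(k,\bL_\xi)=1$, we have $F\xi=h\xi h^{-1}$ for some $h\in\bL(k_s)$. Choose $g\in\bL(k_s)$ with $\mathscr L(g)=h^{-1}$. Then $g\xi g^{-1}$ is fixed by $F$.
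\end{proof}

Fix such a section. It defines a $k$-form $(J,F)$ of $(\bL,F)$. Choose the level $K_0$ of Subsection \ref{ssecfibers} so large that $\cQ=\wt A\rtimes\Gal(K_0/k)$ and that this form and the group $\wt A$ split over $K_0$. The group $J$ extends over $U=\Spec\cO_{S_0}$, for a finite nonempty set $S_0$ containing the places ramified in $K_0$.

The Lang map and the base change to $K_0$ define a $\cQ$-torsor $\mathcal T\to J$. Its fiber at $g\in J(k)$ is a section $\sigma_g$ of $\wt E$, and similarly over $k_v$. Since $\rH^1(k_v,J)=1$, every local section of $\wt E$ arises from a point of $J(k_v)$.

Embed $\cE$ into $\SL(V)$ for some $\mathbf F_p$-vector space $V$. The scheme
$$W=(\mathcal T\times\SL(V))/\cE$$
is smooth over $J$. A point of $W(k_v)$ above $g$ defines a local section of $E$ lifting $\sigma_g$. Every lift arises in this way, because $\SL(V)$-torsors over $k_v$ are trivial. In the same way, unramified lifts arise from $W(\cO_v)$.

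\subsection{The Metaplectic Cover}

We recall two facts from \cite[\S1]{Del96}. For a semisimple simply connected group over a separably closed field and $m$ prime to $p$, the groups $\rH^1(-,\mu_m)$ and $\rH^2(-,\mu_m)$ vanish. A class in $\rH^3(-,\mu_m)$ vanishes if it does on all root subgroups $\SL_2$. By the Hochschild--Serre spectral sequence, it follows that
\begin{equation}\label{eqlow}
\begin{gathered}
\rH^2(J_k^r,\mu_m)=\rH^2(k,\mu_m),\qquad\rH^3(J_k^r,\mu_m)\subseteq\rH^3(J^r_{k_s},\mu_m),\\
\rH^2(W_k,\mu_m)=\rH^2(E,\mu_m).
\end{gathered}
\end{equation}

From now on, cochains on $U$-schemes are sections of a fixed injective resolution of $\mu_m$ on the big \'etale site of $U$. The torsors above pull $\rho\in R$ back to the relative cohomology of $W\to J$. We represent the result by a $3$-cocycle $c_\rho$ on $J$ and a $2$-cochain $b_\rho$ on $W$, with $\rd b_\rho$ equal to the pullback of $c_\rho$.

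By naturality of relative cohomology, an adelic point $(w_v)$ of $W$ above $g\in J(k)$ has obstruction
\begin{equation}\label{eqobgeom}
\ob_\rho=\sum\nolimits_v\inv_v(w_v^*b_\rho-a),\qquad\rd a=g^*c_\rho.
\end{equation}
Let $R_0$ now be the set of $\rho$ for which $c_\rho$ is trivial in $\rH^3(J_k,\mu_m)$. For such $\rho$, \eqref{eqlow} gives a class $\beta_\rho\in B(E)$ which computes $\ob_\rho$ for all $g$.

We treat all $\rho$ at once by taking $c=(c_\rho)$ and $b=(b_\rho)$, with coefficients in $\mu_m^R$. Put $Z=\rH^2(k_v,\mu_m^R)=(\frac1m\Z/\Z)^R$. The following construction is that of Deligne \cite{Del96}.

By \eqref{eqlow} and the K\"unneth formula, after shrinking $U$ there is a cochain $\nu$ on $J\times J$ with
$$\rd\nu=\mathrm{mult}^*c-\mathrm{pr}_1^*c-\mathrm{pr}_2^*c.$$
Let $\wt J_v$ be the set of pairs $(g,\tau)$, where $g\in J(k_v)$ and $\tau$ is a $2$-cochain on $\Spec k_v$, taken modulo coboundaries, with $\rd\tau=g^*c$. Put
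$$(g,\tau)(g',\tau')=(gg',\,\tau+\tau'+(g,g')^*\nu).$$
The defect of associativity is a class in $\rH^2(J_k^3,\mu_m^R)$ which vanishes at the identity. It is zero by \eqref{eqlow}. So $\wt J_v$ is a central extension of $J(k_v)$ by $Z$.

Every $\tau$ extends to an \'etale neighborhood of $g$, and any two extensions agree up to a coboundary on a smaller one. This makes $\wt J_v$ a topological covering group. The map $w\mapsto\wt w=(g,w^*b)$ from $W(k_v)$ to $\wt J_v$ is continuous.

A subgroup of $J(k_v)$ which is pro-$p$ and open, or a nilpotent $p$-group of finite exponent, lifts uniquely to $\wt J_v$, since $|Z|$ is prime to $p$. For $v\notin S_0$, the vanishing of $\rH^2$ and $\rH^3$ of $\cO_v$ gives a canonical lift of $J(\cO_v)$. It contains $\wt w$ for all $w\in W(\cO_v)$.

Let $\wt J$ be the restricted product of the $\wt J_v$, with the copies of $Z$ identified. It is a central extension of $J(\mathbf A)$ by $Z$. By reciprocity, $g\mapsto(g,a)$ lifts $J(k)$ to a lattice in $\wt J$. Formula \eqref{eqobgeom} becomes
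\begin{equation}\label{eqmeta}
\prod\nolimits_v\wt w_v=\ob\cdot\,g\quad\text{in }\wt J,\qquad\ob=(\ob_\rho)_\rho\in Z.
\end{equation}

Let $v_0\notin S_0$ split completely in $K_0$. Write $k_0=k_{v_0}$, with ring of integers $\cO$ and uniformizer $\varpi$. Over $\cO$ we have $(J,F)=(\bL,F)$. Let $\mathfrak G\subseteq\wt J_{v_0}$ be generated by the lifts of $U^\pm(k_0)$. It surjects onto $J(k_0)$, so it is normal in $\wt J$. Put $Z_0=Z\cap\mathfrak G$.

\begin{lem}\label{lemnonsplit}
If a character $(z_\rho)\mapsto\sum n_\rho z_\rho$ of $Z$ kills $Z_0$, then $\sum n_\rho\rho\in R_0$.
\end{lem}
\begin{proof}
Put $c'=\sum n_\rho c_\rho$. By assumption, the extension of $J(k_0)$ defined by $c'$ has a homomorphic section $\epsilon$. It suffices to show that $c'$ is trivial on each root subgroup $\SL_2$ over $k_0$.

Let $x^\pm:\mathbf A^1\to\SL_2$ be the two root groups. Since $\rH^j(\mathbf A^r_{k_0},\mu_m)=\rH^j(k_0,\mu_m)$, we can trivialize $c'$ along $x^\pm$ so that the induced lifts of $x^\pm(k_0)$ are homomorphisms. By uniqueness, these agree with $\epsilon$.

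The products $x^+x^-x^+$ and $x^-x^+x^-$ identify $\mathbf A^1\times\mathbf G_{\mathrm m}\times\mathbf A^1$ with the open sets $V_+=\{g_{21}\ne0\}$ and $V_-=\{g_{12}\ne0\}$. Using $\nu$, we get trivializations of $c'$ on $V_\pm$ which induce $\epsilon$ on $k_0$-points. Their difference $\delta\in\rH^2(V_+\cap V_-,\mu_m)$ thus vanishes at all $k_0$-points.

Consider the residue of $\delta$ along the divisor $V_+\setminus V_-\cong\mathbf G_{\mathrm m}^2$. It vanishes at each $k_0$-point, for otherwise $\delta$ would take nonconstant values on a transversal curve through that point. The residue is the Kummer class of a monomial, so it is zero. Hence $\delta$ extends to $V_+$. By the Mayer--Vietoris sequence, $c'$ is trivial on $V_+\cup V_-$. The complement of this set has codimension $2$, so $c'$ is trivial on $\SL_2$ by purity.
\end{proof}

The map $F-1$ is invertible on the rational cocharacters of $T$. So there is an element $a=\mathscr L(\lambda(\varpi))\in T(k_0)$, for a cocharacter $\lambda$, on which every positive root has positive valuation. Fix a lift $\wt a\in\mathfrak G$. Let $C_0$ be the first congruence subgroup of $J(\cO)$, which we identify with its lift.

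\begin{lem}\label{lemlocal}
For each $j\ge1$ there is $z_j\in Z$ with the following property. For all $g_1,g_2\in C_0$, there is $w\in W(k_0)$ above $g_1a^jg_2$ whose local section has image a $p$-group and which satisfies $\wt w=z_j\,g_1\wt a^jg_2$.
\end{lem}
\begin{proof}
Let $D_0$ be the completed local ring of $(J\times J)_\cO$ at the identity of the special fiber, and let $D=D_0[1/\varpi]$. Let $g_1,g_2\in J(D_0)$ be the universal points. They specialize to every pair in $C_0$. We study the Lang torsor of $g=g_1a^jg_2\in J(D)$. This torsor does not change if $g$ is replaced by $h^{-1}gF(h)$ with $h\in J(D)$.

First replace $g$ by $a^jg_3$, where $g_3=g_2F(g_1)$. For $h\in U^+(D_0)$ congruent to $1$, decompose $g_3F(h)=u(h)\beta(h)$ with $u(h)\in U^+(D_0)$ and $\beta(h)\in TU^-(D_0)$. The map $h\mapsto a^ju(h)a^{-j}$ is a $\varpi$-adic contraction, so it has a fixed point $h$. Then
$$h^{-1}a^jg_3F(h)=a^j\beta(h)=a^jtu^-,$$
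with $u^-\in U^-(D_0)$ and $t\in T(D_0)$ congruent to $1$. By Hensel's lemma and the choice of $a$, we have $a^jt\in\mathscr L(T(D))$. So we may finally replace $g$ by an element of $U^-(D)$. The Lang torsor thus reduces to the $p$-group $(U^-)^F$.

The maximal pro-$p$ quotient of $\pi_1(\Spec D)$ is free, since $\rH^2(D,\Z/p)=0$. The torsor therefore lifts to a torsor under a $p$-subgroup of $H$. The induced $\SL(V)$-torsor reduces to a split unipotent group, so it is trivial. We get a point $w\in W(D)$ above $g_1a^jg_2$.

There are now two trivializations of the pullback of $c$ to $D$. One is $w^*b$. The other is obtained, using $\nu$, from $\wt a^j$ and from trivializations of $g_1^*c$ and $g_2^*c$ over $D_0$. Their difference lies in $\rH^2(D,\mu_m^R)$. By the Gysin sequence for the regular divisor $\varpi=0$ (see \cite{Fuj02}), this group equals $\rH^2(k_0,\mu_m^R)=Z$. So the difference has the same value $z_j$ at all specializations.
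\end{proof}

\subsection{The Mixing Argument}

\begin{proof}[Proof of Proposition \ref{proplie}]
Choose a level $K'\supseteq K_0$ adapted to the $\beta_\rho$ for $\rho\in R_0$. By Lemma \ref{lemformal}, we may assume that $S$ contains $S_0$ and the places ramified in $K'$, and that
\begin{equation}\label{eqRzerowild}
\sum\nolimits_{v\in S}\beta_\rho(s_v)=0\qquad\text{for }\rho\in R_0.
\end{equation}
Add to $S$ places forcing properness, and choose $v_0\notin S$ completely split in $K'$.

\emph{Step 1: Mixing.} Let $\mathfrak H$ be the closure of $J(k)\mathfrak G$ in $\wt J$. By strong approximation, $\mathfrak HZ=\wt J$. So $\mathfrak H$ is an open subgroup of finite index, and $J(k)\backslash\mathfrak H$ has finite volume. We claim that right translation by $\wt a$ is weakly mixing on this space.

Let $f$ be an $L^2$ eigenfunction of $\wt a$. Conjugation by $\wt a^{\pm1}$ contracts the lift of $U^\pm(k_0)$ to the identity. For $u$ in this lift we therefore have
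$$\|uf-f\|=\|\wt a^{\pm j}u\wt a^{\mp j}f-f\|\longrightarrow0.$$
This is Mautner's argument, and it shows that $f$ is invariant under $\mathfrak G$. As $\mathfrak G$ is normal, $f$ is also left invariant under $J(k)\mathfrak G$, and hence constant. This proves the claim.

By the Koopman--von Neumann theorem, the following holds for each $x\in\mathfrak H$ and each compact open subgroup $C\subseteq\mathfrak H$:
\begin{equation}\label{eqmix}
J(k)\cap xC\wt a^jC\ne\varnothing\quad\text{for all $j\geq 1$ in a set of density one}.
\end{equation}

\emph{Step 2: Approximation.} For $v\in S$, choose $w_v\in W(k_v)$ inducing $s_v$. The map $W\to J$ is smooth. So there is a compact open subgroup $C_v\subseteq\wt J_v$ such that each element of $\wt w_vC_v$ has the form $\wt w$, for a point $w$ whose local section is equivalent to $s_v$. Put $C_{v_0}=C_0$, and $C_v=J(\cO_v)$ at the remaining places. Let $C$ be the intersection of $\mathfrak H$ with the image of $\prod_vC_v$.

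Put $x=\prod_{v\in S}\wt w_v$. The elements $z\in Z$ with $zx\in\mathfrak H$ form a coset $\Sigma$ of $Z\cap\mathfrak H$. By \eqref{eqmix} there is a single $j$ such that, for every $z\in\Sigma$, we can find
$$g_z\in J(k)\cap zxC\wt a^jC.$$
Lift $g_z$ to an adelic point $(w_v')$ of $W$. On $S$ use the choice of $C_v$, at $v_0$ use Lemma \ref{lemlocal}, and elsewhere take integral points. We then have $\prod_v\wt w_v'=z_jz^{-1}g_z$. By \eqref{eqmeta}, the obstruction of this adelic point is $z_jz^{-1}$.

\emph{Step 3: Conclusion.} For $\rho\in R_0$, the component $\ob_\rho$ equals $\sum_v\beta_\rho(w'_v)$. It vanishes by \eqref{eqRzerowild} and Lemma \ref{lemtame}(b). Since $\ob_\rho$ is additive in $\rho$, Lemma \ref{lemnonsplit} shows that every character of $Z/Z_0$ kills the obstruction. So $z_jz^{-1}\in Z_0\subseteq Z\cap\mathfrak H$ for all $z\in\Sigma$.

The coset $z_j\Sigma^{-1}$ is therefore the subgroup $Z\cap\mathfrak H$ itself, and we may take $z=z_j$. For this $z$ all obstructions vanish. The section $\sigma_{g_z}$ is proper, and we conclude by Lemma \ref{lemuniform}.
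\end{proof}

\section{Applications}

In this section we first combine the three descent statements into the main result on gerbes and translate it to homogeneous spaces. We then deduce the consequences in Galois theory.

\subsection{The Main Result and Proof}

\begin{thm}\label{thmgerbe}
Let $E$ be a finite gerbe over $k$ whose kernel $H$ is of type $\mathrm L(p)$. Let $s$ be an unobstructed family and $S$ a finite set of places. Then $E$ has a section which is equivalent to $s_v$ at all $v\in S$.
\end{thm}
\begin{proof}
We use induction on $|H|$, the case $H=1$ being trivial. Let $N$ be maximal among the proper subgroups of $H$ which are normal in $E$. Then $H/N$ is a simple $\mathbf F_\ell[\Gamma]$-module for some prime $\ell$, or a power of a simple group of Lie type in characteristic $p$. Descent holds for $(E,N)$ by Proposition \ref{proptame}, \ref{propp} or \ref{proplie}. We apply the induction hypothesis to the resulting gerbe $E_\sigma$, whose kernel $N$ is of type $\mathrm L(p)$.
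\end{proof}

\begin{thm}\label{thmhom}
Let $X$ be a homogeneous space of a semisimple simply connected group $\mathbf G$ over $k$, whose geometric stabilizer is finite \'etale of type $\mathrm L(p)$.
\begin{enumerate}[(a)]
\item There is a finite subgroup $\mathcal B\subseteq\Br_{\mathrm{nr}}(X)$ of order prime to $p$, whose elements vanish on $X(k_v)$ for almost all $v$, such that $X(k)$ is dense in $(\prod_vX(k_v))^{\mathcal B}$.
\item If $X^c$ is a smooth compactification of $X$, then $X^c(k)$ is dense in $X^c(\mathbf A)^{\Br}$.
\end{enumerate}
\end{thm}
\begin{proof}
A point of $X(k_s)$ defines a pro-\'etale Galois cover $\mathbf G_{k_s}\to X$. Its group is a finite gerbe $E$, whose kernel is the stabilizer. A point of $X(k_v)$ defines a local section up to equivalence. Two points define equivalent sections if and only if they lie in the same $\mathbf G(k_v)$-orbit. A section of $E$ descends the cover to an equivariant map from a $\mathbf G$-torsor to $X$. As $\rH^1(k,\mathbf G)=1$, every section comes from a point of $X(k)$.

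The cover also gives a map $B(E)\to\Br(X)$, compatible with evaluation. Let $\mathcal B$ be the image of a finite subgroup which generates $B_\omega(E)$ modulo constants. Apply Lemma \ref{lemunram} to the completions of $k(X)$ at the discrete valuations trivial on $k$. This shows that $\mathcal B\subseteq\Br_{\mathrm{nr}}(X)$.

A family $(x_v)$ orthogonal to $\mathcal B$ defines an unobstructed family of $E$. By Theorem \ref{thmgerbe}, there is $x\in X(k)$ in the orbit of $x_v$ for all $v$ in a given finite set. Weak approximation for $\mathbf G$ now proves (a).

For (b), note that $\mathcal B$ extends to $X^c$ by purity. Its evaluation is locally constant, and $X(k_v)$ is dense in $X^c(k_v)$. So (b) follows from (a).
\end{proof}

\subsection{Embedding Problems and the Grunwald Problem}

\begin{cor}\label{corembed}
Let $K/k$ be a finite Galois extension and $\cE\to\Gal(K/k)$ a surjection of finite groups with kernel of type $\mathrm L(p)$. The following are equivalent:
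\begin{enumerate}[(1)]
\item The map $\Gamma\to\Gal(K/k)$ lifts to a surjection $\Gamma\to\cE$.
\item It lifts to a homomorphism $\Gamma\to\cE$.
\item The gerbe $\cE\times_{\Gal(K/k)}\Gamma$ has an unobstructed family.
\end{enumerate}
In particular, every split embedding problem over $k$ with kernel of type $\mathrm L(p)$ has a proper solution.
\end{cor}
\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by reciprocity. Suppose that (3) holds. The group $B_\omega$ is finite modulo constants, so the family remains unobstructed when we change it arbitrarily at places outside some finite set. We may thus force properness as in Subsection \ref{sseclang}, and then apply Theorem \ref{thmgerbe}.
\end{proof}

\begin{cor}\label{corgrunwald}
Let $H$ be a finite \'etale $k$-group of type $\mathrm L(p)$, and let $S$ be a finite set of places at which it is unramified. Then the map
$$\rH^1(k,H)\longrightarrow\prod\nolimits_{v\in S}\rH^1(k_v,H)$$
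is surjective. If $H$ is constant, any homomorphisms $\Gamma_v\to H$, for $v\in S$, are induced up to conjugacy by a Galois extension of $k$ with group $H$.
\end{cor}
\begin{proof}
Let $E=H\rtimes\Gamma$, and let $K_0$ be the splitting field of $H$ with $\mu_{(|H|^3)'}$ adjoined. It is unramified on $S$. Apply Lemma \ref{lemuniform} with $N=H$. Since $\cE\to\cQ$ splits, every $c_\rho$ is a coboundary on $\cQ$. So, up to a constant, each $\beta\in B_\omega(E)$ is a class to which $K_0$ is adapted, and we may normalize it to vanish on the zero section.

By Lemma \ref{lemunram}, such a class vanishes on all local sections at $v\in S$, including the wildly ramified ones. Hence any local sections on $S$, completed by the zero section elsewhere, form an unobstructed family. We conclude by Theorem \ref{thmgerbe}, forcing properness for the last statement.
\end{proof}

\begin{thebibliography}{NSW08}
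\bibitem[Bor96]{Bor96} M.\ Borovoi, \emph{The Brauer--Manin obstructions for homogeneous spaces with connected or abelian stabilizer}, J.\ reine angew.\ Math.\ 473 (1996).
\bibitem[BN24]{BN24} E.\ Boughattas, D.\ Neftin, \emph{The Grunwald problem and homogeneous spaces with non-solvable stabilisers}, arXiv:2404.09874.
\bibitem[Del96]{Del96} P.\ Deligne, \emph{Extensions centrales de groupes alg\'ebriques simplement connexes et cohomologie galoisienne}, Publ.\ Math.\ IH\'ES 84 (1996), 35--89.
\bibitem[DH22]{DH22} C.\ Demarche, D.\ Harari, \emph{Local-global principles for homogeneous spaces of reductive groups over global function fields}, Ann.\ H.\ Lebesgue 5 (2022).
\bibitem[DLA19]{DLA19} C.\ Demarche, G.\ Lucchini Arteche, \emph{Le principe de Hasse pour les espaces homog\`enes: r\'eduction au cas des stabilisateurs finis}, Compos.\ Math.\ 155 (2019).
\bibitem[Dem26]{Dem26} J.\ L.\ Demeio, \emph{Solvable descent and the Grunwald problem for solvable groups}, arXiv:2604.18099.
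\bibitem[\DJ on25]{Don25} A.\ \DJ onlagi\'c, \emph{Separable pseudo-reductive bands with applications to rational points}, arXiv preprint (2025).
\bibitem[Dou76]{Dou76} J.-C.\ Douai, \emph{2-cohomologie galoisienne des groupes semi-simples}, thesis, Lille (1976).
\bibitem[Fuj02]{Fuj02} K.\ Fujiwara, \emph{A proof of the absolute purity conjecture (after Gabber)}, Adv.\ Stud.\ Pure Math.\ 36 (2002).
\bibitem[GLS98]{GLS98} D.\ Gorenstein, R.\ Lyons, R.\ Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer.\ Math.\ Soc.\ (1998).
\bibitem[Hri94]{Hri94} D.\ Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math.\ J.\ 75 (1994).
\bibitem[Hri07]{Hri07} D.\ Harari, \emph{Quelques propri\'et\'es d'approximation reli\'ees \`a la cohomologie galoisienne d'un groupe alg\'ebrique fini}, Bull.\ Soc.\ Math.\ France 135 (2007).
\bibitem[Har69]{Har69} G.\ Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent.\ Math.\ 7 (1969).
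\bibitem[Har75]{Har75} G.\ Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J.\ reine angew.\ Math.\ 274/275 (1975).
\bibitem[HW20]{HW20} Y.\ Harpaz, O.\ Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J.\ Amer.\ Math.\ Soc.\ 33 (2020).
\bibitem[Mil06]{Mil06} J.\ S.\ Milne, \emph{Arithmetic duality theorems}, 2nd ed.\ (2006).
\bibitem[Neu79]{Neu79} J.\ Neukirch, \emph{On solvable number fields}, Invent.\ Math.\ 53 (1979).
\bibitem[NSW08]{NSW08} J.\ Neukirch, A.\ Schmidt, K.\ Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer (2008).
\bibitem[Nor94]{Nor94} M.\ V.\ Nori, \emph{Unramified coverings of the affine line in positive characteristic}, in: Algebraic geometry and its applications, Springer (1994).
\bibitem[PS22]{PS22} A.\ P\'al, T.\ M.\ Schlank, \emph{Brauer--Manin obstruction to the local-global principle for the embedding problem}, Int.\ J.\ Number Theory 18 (2022), 1535--1565.
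\bibitem[Pra77]{Pra77} G.\ Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann.\ of Math.\ 105 (1977).
\bibitem[Smi17]{Smi17} A.\ Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.
\bibitem[Tan11]{Tan11} Nguyen Duy Tan, \emph{Embedding problems with local conditions and the admissibility of finite groups}, arXiv:1102.3984.
\end{thebibliography}

\end{document}
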